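\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ve}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bt}{\boldsymbol{\theta}}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title{Diophantine inequalities in many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F_1,\ldots,F_R$ be integral forms of large degree $d$. Suppose that every nontrivial linear combination of them has singular locus of codimension at least
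\[
 2^{(1-\delta)d},\qquad \delta=10^{-6}R^{-3}.
\]
We prove that every indefinite irrational real combination takes a dense set of values at integer points. This is an Oppenheim theorem with exponentially fewer variables than Weyl differencing requires. We also obtain an asymptotic formula with a power saving and, for algebraic coefficients, polynomially shrinking gaps between values. For two forms in separate variables, codimension $200d^32^{7d/8}$ is enough.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Inequalities in many variables}

A real form is \emph{irrational} if it is not a multiple of an integral form. Margulis \cite{Mar89} proved Oppenheim's conjecture, that a nondegenerate indefinite irrational quadratic form in at least three variables takes a dense set of values at integer points. Davenport and Heilbronn \cite{DH46} had earlier treated diagonal forms in five variables. For positive definite irrational quadratic forms in at least nine variables, Bentkus and G\"otze \cite{BG99} proved the Davenport--Lewis conjecture that the gaps between values tend to zero.

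Less is known about non-diagonal forms of degree $d\ge3$. Schmidt \cite{Sch80} showed that real forms of odd degree take arbitrarily small values when the number of variables is extremely large. Chow \cite{Cho17} treated irrational shifts of integral forms with a number of variables of order $d2^d$, as in Birch's theorem on equations \cite{Bir62}. Birch's condition was improved by Browning and Prendiville \cite{BP17}, and Diao and Wurzinger \cite{DW26} recently reduced it to $2^{d+1}-3$ by a dilated form of van der Corput differencing. The factor $2^d$ common to these bounds comes from applying the Cauchy--Schwarz inequality about $d$ times. We lower the base $2$ for inequalities whose coefficients span a rational vector space of bounded dimension.

Let $R\ge2$, and let $\bF=(F_1,\ldots,F_R)$ be forms of degree $d$ in $\ZZ[x_1,\ldots,x_n]$. Put
\[
 \sigma=\max_{\boldsymbol\lambda\in\CC^R\setminus\{\mathbf 0\}}
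 \dim\{\bx\in\CC^n:\nabla(\boldsymbol\lambda\cdot\bF)(\bx)=\mathbf 0\}.
\]
For a nonsingular system $\bF=\mathbf 0$ one has $\sigma\le R-1$.

\begin{theorem}\label{thm:main}
Let $\delta=10^{-6}R^{-3}$, let $d$ be sufficiently large in terms of $R$, and suppose that
\begin{equation}\label{eq:hyp}
 n-\sigma\ge 2^{(1-\delta)d}.
\end{equation}
If $\bt\in\RR^R$ and $F=\bt\cdot\bF$ is irrational and indefinite, then $F(\ZZ^n)$ is dense in $\RR$.
\end{theorem}

No Diophantine condition is imposed on $\bt$. We know of no earlier result for general inequalities of this kind with $c^d$ variables and $c<2$. The theorem falls well short of the polynomial bound that one expects, and that Hase-Liu \cite{HL26} has obtained for equations over function fields. The gain $\delta$ is small and depends on $R$, and the proof uses irrationality in an essential way.

Theorem~\ref{thm:main} follows from a counting result. Reorder the forms so that $\theta_1\ne0$ and $\vartheta=\theta_2/\theta_1$ is irrational. Call $X\ge1$ a \emph{good scale} for $\vartheta$ if
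\begin{equation}\label{eq:good}
 \|t\vartheta\|\ge X^{-1-1/d}\quad\text{for all integers }1\le t\le X.
\end{equation}
There are always arbitrarily large good scales. Indeed, if $q$ is the denominator of a convergent of $\vartheta$, then $\|t\vartheta\|\ge1/(2q)$ for $1\le t\le q/2$. If $\vartheta$ is algebraic, then all large scales are good by Roth's theorem.

Fix a smooth $\omega\colon\RR^n\to[0,1]$ whose support is a compact subset of $(-1,1)^n$ on which $\nabla F\neq\mathbf 0$. Define
\[
 N_\omega(B;\tau,\eta)=\sum_{\substack{\bx\in\ZZ^n\\|F(\bx)-\tau|<\eta}}\omega(\bx/B).
\]
Let $\mathfrak J_\omega$ be the density of the image of the measure $\omega(\by)\,\mathrm d\by$ under $F$. It is smooth, and $\mathfrak J_\omega(t)>0$ if $\omega$ is positive somewhere on $F=t$.

\begin{theorem}\label{thm:count}
Assume \eqref{eq:hyp}, with $d$ sufficiently large in terms of $R$, and let $F=\bt\cdot\bF$ be irrational. If $B$ is large and $B^{d/4}$ is a good scale, then
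\begin{equation}\label{eq:asymptotic}
 N_\omega(B;\tau,\eta)=2\eta\,\mathfrak J_\omega(\tau/B^d)B^{n-d}+O(\eta B^{n-d-1}),
\end{equation}
uniformly for $\tau\in\RR$ and $B^{-\delta d}\le\eta\le1$.
\end{theorem}

\begin{corollary}\label{cor:gaps}
Suppose in addition that $\vartheta$ is algebraic and that $F$ takes a positive value. Then for every sufficiently large $\tau$ there is $\bx\in\ZZ^n$ with $|F(\bx)-\tau|<\tau^{-\delta}$.
\end{corollary}

\subsection{Separated variables}

When the two generators of a pencil have no variable in common, the base can be lowered to $2^{7/8}=1.834\ldots$.

\begin{theorem}\label{thm:split}
Let $d\ge25$, and let $G_1,G_2$ be integral forms of degree $d$ in disjoint sets of variables, $n$ in total. Suppose that the singular locus of each has codimension at least
\[
 200d^3\,2^{7d/8}.
\]
Let $F=G_1+\vartheta G_2$ with $\vartheta$ irrational. If $B$ is large and $B^{d/2}$ is a good scale, then \eqref{eq:asymptotic} holds uniformly for $\tau\in\RR$ and $B^{-1}\le\eta\le1$.
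\end{theorem}

\subsection*{Overview of the paper}

We use the Davenport--Heilbronn method with the sum
\[
 S(\alpha)=\sum_{\bx\in\ZZ^n}\omega(\bx/B)e(\alpha F(\bx)).
\]
In Section~\ref{sec:diff} we difference only $k<d$ times, with shifts divisible by $m_1,\ldots,m_k$. This suffices if $m_1\cdots m_k\alpha\bt$ is close to a suitable point modulo $\ZZ^R$. The dilations, and the plan of measuring the set of $\alpha$ for which none can be found, come from \cite{DW26}. Heath-Brown \cite{HB10} had earlier used factorable approximations to irrational numbers for cubic Weyl sums.

Section~\ref{sec:exc} bounds this exceptional set for every real $\bt$. Since we stop early, the set is too large to discard. In Section~\ref{sec:vino} we save a moderate power of $B$ on it. The tool is a step from Vinogradov's method, which lowers the degree by $4r$ at a cost of about $\binom{5r}{r}$ instead of $2^{4r}$. The theorems are proved in Sections~\ref{sec:circle} and~\ref{sec:split}.

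\subsection*{Notation}
We put $K=n-\sigma$ and $e(t)=\exp(2\pi it)$. We use $|\cdot|$ for the maximum norm, $\|\cdot\|$ for the distance to the nearest integer point, and $\partial_\bv$ for $\bv\cdot\nabla$. The parameter $B$ is always sufficiently large. Implied constants may depend on $\bF,\bt,\omega$ and $\ve>0$, and so on $n,d,R$.

\section{Dilated van der Corput differencing}\label{sec:diff}

In this section $R\ge1$ and $\bt\ne\mathbf0$ are arbitrary. Fix $2\le k\le d-1$ and put
\begin{equation}\label{eq:parameters}
 g=d-k,\qquad \Delta=B^{g+1},\qquad H=B^{1/(6d)},\qquad
 \gamma_0=B^{-g}H^{1/2-k}.
\end{equation}

\begin{proposition}\label{prop:pointwise}
Let $m_1,\ldots,m_k\le B/H^3$ be positive integers with product $m$. Suppose that $\|(m\alpha-\gamma)\bt\|\le\Delta^{-1}$ for some real $\gamma$ with $\gamma_0\le|\gamma|\le2^k\gamma_0$. Then
\begin{equation}\label{eq:pointwise}
 S(\alpha)\ll B^{\,n-K/(12d^22^k)}.
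\end{equation}
The implied constant depends on $\omega$ only through bounds for finitely many of its derivatives.
\end{proposition}

The differencing ends with an archimedean phase, controlled by the map
\[
 \Phi(\bv_1,\ldots,\bv_{k-1},\by)=\nabla\partial_{\bv_1}\cdots\partial_{\bv_{k-1}}F(\by).
\]

\begin{lemma}\label{lem:sublevel}
The function $|\Phi|^{-K/d}$ is locally integrable on $\RR^{kn}$.
\end{lemma}

\begin{proof}
The components of $\Phi$ are forms of degree $d-1$. On the diagonal $\bv_1=\cdots=\bv_{k-1}=\by$, the map $\Phi$ is a nonzero multiple of $\nabla F(\by)$. The complex zero set of $\Phi$ is a cone, so it has codimension at least $K$.

By de Fernex, Ein and Musta\c t\u a \cite[Theorem~3.4]{dFEM03}, an ideal generated by forms of degree $D$ has log canonical threshold at least $c/D$, where $c$ is the codimension of the non log terminal locus at the threshold. That locus lies in the zero set. Hence the ideal of $\Phi$ has threshold at least $K/(d-1)$.

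Take a log resolution defined over $\RR$, as in \cite{Sai07}. Near each real point, the pullback of $|\Phi|$ and the Jacobian are comparable to $\prod|z_i|^{a_i}$ and $\prod|z_i|^{b_i}$, where $b_i+1\ge a_iK/(d-1)$. Thus $b_i-a_iK/d>-1$ for every $i$. Since the resolution is proper, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pointwise}]
Fix a nonzero smooth $\psi\ge0$ supported in $(-\frac12,\frac12)^n$. Let $\pi$ be the probability measure on $\ZZ^n$ proportional to $\psi(\bu/H)$, and put
\[
 \varpi(\bu)=\sum_{\bu'}\pi(\bu+\bu')\pi(\bu').
\]
Then $\varpi(\bu)=H^{-n}W(\bu/H)$, where $W$ is supported in $[-1,1]^n$ and each of its derivatives is $O(1)$.

If $f$ is supported in $|\bx|\le B$, then translation and Cauchy--Schwarz give
\begin{align*}
 \Big|B^{-n}\sum_\bx f(\bx)\Big|^2
 &\ll B^{-n}\sum_\bx\Big|\sum_\bu\pi(\bu)f(\bx+m_i\bu)\Big|^2\\
 &=\sum_\bu\varpi(\bu)B^{-n}\sum_\bx f(\bx+m_i\bu)\overline{f(\bx)}.
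\end{align*}
We apply this $k$ times, using Cauchy--Schwarz in the earlier shifts at each stage. With $D_{\mathbf h}F(\bx)=F(\bx+\mathbf h)-F(\bx)$, we obtain
\begin{equation}\label{eq:box}
 |B^{-n}S(\alpha)|^{2^k}\ll B^{-n}\sum_{\bx,\bu_1,\ldots,\bu_k}
 w\prod_{i=1}^k\varpi(\bu_i)\,
 e\big(\alpha D_{m_1\bu_1}\cdots D_{m_k\bu_k}F(\bx)\big).
\end{equation}
Here $w$ is the product of $\omega((\bx+\sum_{i\in I}m_i\bu_i)/B)$ over $I\subseteq\{1,\ldots,k\}$.

Every monomial of $D_{\mathbf h_1}\cdots D_{\mathbf h_k}\bF$ involves every $\mathbf h_i$. Therefore
\[
 D_{m_1\bu_1}\cdots D_{m_k\bu_k}\bF(\bx)=m\,\mathbf P(\bu_1,\ldots,\bu_k,\bx),
\]
where $\mathbf P$ has integer coefficients. Write $\bu_i=H\bv_i$ and $\bx=B\by$. Since $m_iH/B\le H^{-2}$, we have
\[
 \mathbf P=B^gH^k\big(\partial_{\bv_1}\cdots\partial_{\bv_k}\bF(\by)+H^{-2}\mathbf P'\big)
\]
for polynomials $\mathbf P'$ in $\bv_1,\ldots,\bv_k,\by$ with coefficients $O(1)$.

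Put $\Lambda=|\gamma|B^gH^k\asymp H^{1/2}$. By hypothesis $m\alpha\bt\equiv\gamma\bt+O(\Delta^{-1})$ modulo $\ZZ^R$, and $B^gH^k\le\Delta$. At integer points, the phase in \eqref{eq:box} is thus congruent modulo $1$ to
\[
 \pm\Lambda\,\bv_k\cdot\Phi(\bv_1,\ldots,\bv_{k-1},\by)
\]
plus a polynomial with coefficients $O(1)$. We absorb that polynomial into the weight, which then has bounded derivatives in $\bv_k$.

As $\Lambda|\Phi|=o(H)$, Poisson summation bounds the weighted sum over $\bu_k$ by $O((1+\Lambda|\Phi|)^{-K/d})$. The other rescaled variables lie on a grid of mesh at most $1/H$, and $1+\Lambda|\Phi|$ varies by a bounded factor on each cell. Lemma~\ref{lem:sublevel} now gives
\[
 |B^{-n}S(\alpha)|^{2^k}\ll\int_{[-2,2]^{kn}}(1+\Lambda|\Phi|)^{-K/d}
 \ll\Lambda^{-K/d}\ll B^{-K/(12d^2)}.\qedhere
\]
\end{proof}

For small $\alpha$, suitable dilations always exist.

\begin{lemma}\label{lem:small}
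The bound \eqref{eq:pointwise} holds for $B^{1/2-d}\le|\alpha|\le\Delta^{-1}$.
\end{lemma}

\begin{proof}
Put $X=\gamma_0/|\alpha|$, so that $1\le X\le B^{k-1/2}$. Take $m_i=\lceil X^{1/k}\rceil$ and $\gamma=m\alpha$. Then $m_i\le2B^{1-1/(2k)}\le B/H^3$ and $\gamma_0\le|\gamma|\le2^k\gamma_0$.
\end{proof}

\section{The measure of the exceptional set}\label{sec:exc}

Let $E$ be the set of $\alpha$ with $\Delta^{-1}\le|\alpha|\le\Delta$ for which the hypotheses of Proposition~\ref{prop:pointwise} cannot be met.

\begin{proposition}\label{prop:metric}
Let $R\ge2$ and $15R^2(g+1)\le d$. For every $\bt\ne\mathbf0$ we have
\[
 \meas(E)\ll B^{-d}\Delta^{14R^2}.
\]
\end{proposition}

For $B\le M\le B^{k-1}$, let $\mathbb E_M$ denote the average over positive integers $m_1,\ldots,m_k\le M^{1/k}$. These are all at most $B/H^3$. With $m=m_1\cdots m_k$, put $\mathcal E_M(\phi)=\mathbb E_M\,e(\phi m)$. We need Vinogradov's bilinear estimate in the following form.

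\begin{lemma}\label{lem:bilinear}
Let $|\phi-a/q|\le q^{-2}$ with $(a,q)=1$. If $1\le q,X\le B^d$ and $|c_\xi|\le1$, then
\[
 \sum_{1\le\xi\le X}c_\xi\,\mathcal E_M(\xi\phi)\ll
 B^\ve X\Big(\frac1q+\frac1{M^{1/3}}+\frac q{XM}\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $u=\xi m_1\cdots m_{\lfloor k/2\rfloor}$ and let $v$ be the product of the other $m_i$. Their ranges $U,V$ satisfy $UV=XM$ and $U,V\ge M^{1/3}$. The sum is $O(M^{-1})$ times a bilinear sum in $e(\phi uv)$ with coefficients $O(B^\ve)$. By Cauchy--Schwarz, the square of the bilinear sum is
\[
 \ll B^\ve UV\Big(U+\sum_{1\le h\le V}\min(UV/h,\|h\phi\|^{-1})\Big).
\]
The last sum is $\ll B^\ve(UV/q+V+q)$ by \cite[Lemma~2.2]{Vau97}.
\end{proof}

Fix a smooth $\chi\ge0$ supported in $[-1,1]^R$ with $\widehat\chi\ge0$ and $\widehat\chi(\mathbf0)=1$; an autocorrelation will do. Define
\[
 Z(\alpha)=\Delta^R\,\mathbb E_M\sum_{\mathbf b\in\ZZ^R}
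 \chi\big(\Delta((m\alpha-\gamma_0)\bt-\mathbf b)\big).
\]
If $Z(\alpha)\ne0$, then Proposition~\ref{prop:pointwise} applies. By Poisson summation,
\begin{equation}\label{eq:Z}
 Z(\alpha)=\sum_{\bxi\in\ZZ^R}\widehat\chi(\bxi/\Delta)\,
 \mathbb E_M\,e\big((m\alpha-\gamma_0)\,\bxi\cdot\bt\big).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:metric}]
We first choose $M$ so that every relevant $\bxi\cdot\bt$ is either very small or fairly large. Put $L=\Delta^{R+1}$, and for $0\le j\le R$ let
\[
 M_j=B^{k-1}\Delta^{-(5R+6)j},\qquad
 I_j=\Big[\frac1{100\Delta M_j},\frac{\Delta L^3}{M_j}\Big].
\]
Then $\min I_{j+1}/\max I_j=\Delta^{2R+1}/100$.

Suppose that each $I_j$ contains some $|\bxi_j\cdot\bt|$ with $\bxi_j\in\ZZ^R$ and $|\bxi_j|\le\Delta^2$. Cramer's rule gives a nontrivial integer relation $\sum c_j\bxi_j=\mathbf0$ with $c_j\ll\Delta^{2R}$. In $\sum c_j\,\bxi_j\cdot\bt=0$, the last nonzero term exceeds all the others combined, which is absurd. So some $I_j$ contains no such number, and we take $M=M_j$. Since $B^{k-1}=B^d/\Delta$ and $\Delta^{15R^2}\le B^d$,
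\begin{equation}\label{eq:M}
 M\ge B^d\Delta^{-5R^2-6R-1}\ge L^9.
\end{equation}

Let $\alpha\in E$, so that $Z(\alpha)=0$. The terms of \eqref{eq:Z} with $|\bxi|>\Delta^2$ contribute $O(\Delta^{-1})$. If $|\bxi\cdot\bt|<1/(100\Delta M)$, then the phase is at most $1/50$ in size and the term has nonnegative real part. The term $\bxi=\mathbf0$ equals $1$. As $\sum\widehat\chi(\bxi/\Delta)\ll\Delta^R$, there must be a vector $\bxi$ with
\begin{equation}\label{eq:xi}
 |\bxi|\le\Delta^2,\qquad |\bxi\cdot\bt|>\Delta L^3/M,\qquad
 |\mathcal E_M(\alpha\,\bxi\cdot\bt)|>1/L.
\end{equation}

Dirichlet's theorem gives coprime $a,q$ with $1\le q\le M/L^3$ and
\begin{equation}\label{eq:approx}
 |q\alpha\,\bxi\cdot\bt-a|\le L^3/M.
\end{equation}
If $q>L^3$, then Lemma~\ref{lem:bilinear} with $X=1$ and \eqref{eq:M} give $\mathcal E_M(\alpha\,\bxi\cdot\bt)\ll B^\ve L^{-3/2}$, contrary to \eqref{eq:xi}. Hence $q\le L^3$. Also $a\ne0$, by \eqref{eq:xi} and $|\alpha|\ge\Delta^{-1}$.

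Fix $\bxi$ and $q$, and put $\lambda=q|\bxi\cdot\bt|$. Then $1\le|a|\le2\lambda\Delta$, and each $a$ confines $\alpha$ to an interval of length $2L^3/(\lambda M)$. These intervals have total length at most $8\Delta L^3/M$. Summing over $\bxi$ and $q$, and using $R\ge2$, we find that
\[
 \meas(E)\ll\Delta^{2R+1}L^6/M\le B^{-d}\Delta^{5R^2+14R+8}\le B^{-d}\Delta^{14R^2}.\qedhere
\]
\end{proof}

\section{A bound on the exceptional set}\label{sec:vino}

Let $d$ be sufficiently large in terms of $R$, and put
\begin{equation}\label{eq:rs}
 r=2\lfloor d/1024\rfloor,\qquad \ell=256r,\qquad s=40\binom{5r}{r}.
\end{equation}
Then $r\ge d/520$ and $\ell\le d/2$. From $\binom{5r}r\le(5^5/4^4)^r$ we get $s\le2^{3.7r}$.

\begin{proposition}\label{prop:vino}
Suppose that $K\ge2^{d-r/4}$. Let $\bb\in\RR^R$ satisfy $\|q\bb\|>B^{-3d/8}$ for all integers $1\le q\le B^{d/8}$. Then
\[
 \sum_{\bx\in\ZZ^n}\omega(\bx/B)e(\bb\cdot\bF(\bx))\ll B^{\,n-r/(25R)}.
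\]
\end{proposition}

We need three lemmas. The first bounds the number of solutions of a Parsell--Vinogradov system. Much sharper estimates are available \cite{PPW13,GZ19}, but a Hilbert function argument in the spirit of Nie and Wang \cite{NW15} is enough here. For $\by_i,\by_i'\in\ZZ^r$ and a multi-index $\kappa$, put
\[
 \mu_\kappa=\sum_{i=1}^s\big(\by_i^\kappa-(\by_i')^\kappa\big),
\]
and write $|\kappa|_1$ for the order of $\kappa$.

\begin{lemma}\label{lem:moments}
The number of $\by_1,\ldots,\by_s,\by_1',\ldots,\by_s'\in[1,T]^r\cap\ZZ^r$ with $\mu_\kappa=0$ for all $|\kappa|_1\le\ell$ is $O(T^{3rs/2})$.
\end{lemma}

\begin{proof}
Fix the $\by_i$. Let $\mathcal Y\subseteq\CC^r$ be the common zero set of the real polynomials of degree at most $\ell/2$ that vanish at all of them. For each such polynomial $p$ we have $\sum p(\by_i')^2=\sum p(\by_i)^2=0$. Thus every $\by_i'$ lies on $\mathcal Y$.

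The polynomials of degree at most $\ell/2$ restrict to a space of dimension at most $s$ on $\mathcal Y$. If $\dim\mathcal Y\ge r/2$, then some $r/2$ coordinates are algebraically independent on a component. This would give
\[
 s\ge\binom{128r+r/2}{r/2}\ge257^{r/2}>2^{4r},
\]
which is false. So $\mathcal Y$ has dimension less than $r/2$ and degree $O(1)$, and there are $O(T^{r/2})$ choices for each $\by_i'$.
\end{proof}

The \emph{Birch locus} of a system of forms is the set of complex points at which their gradients are linearly dependent. Given $\bv_1,\ldots,\bv_r$, write $\partial^\kappa=\partial_{\bv_1}^{\kappa_1}\cdots\partial_{\bv_r}^{\kappa_r}$.

\begin{lemma}\label{lem:directions}
Suppose that $K\ge2^{d-r/4}$. There are $\bv_1,\ldots,\bv_r\in\ZZ^n$ such that, for each $1\le i\le\ell$, the system
\[
 \partial^\kappa F_\nu\qquad(|\kappa|_1=i,\ 1\le\nu\le R)
\]
has Birch locus of codimension at least $K/2$.
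\end{lemma}

\begin{proof}
Fix $i$. The number of forms in the system is at most $R\binom{\ell+r}r\le R2^{10r}\le K/2$. For a nonzero complex vector $(\lambda_{\kappa,\nu})$, consider the cone of $(\bv_1,\ldots,\bv_r,\bx)$ satisfying
\[
 \sum_{\kappa,\nu}\lambda_{\kappa,\nu}\nabla\partial^\kappa F_\nu(\bx)=\mathbf0.
\]
Choose $\mathbf t\in\CC^r$ so that the numbers $c_\nu=\sum_\kappa\lambda_{\kappa,\nu}\mathbf t^\kappa$ are not all zero. On the subspace $\bv_j=t_j\bx$, the equation becomes $\nabla(\mathbf c\cdot\bF)(\bx)=\mathbf0$. The cone therefore has dimension at most $rn+\sigma$.

The union of these cones has dimension at most $rn+\sigma+K/2$. Its fibres over a nonempty Zariski open set of $(\bv_1,\ldots,\bv_r)$ thus have dimension at most $\sigma+K/2=n-K/2$. The intersection of these open sets over $i$ contains an integer point.
\end{proof}

The third lemma is Birch's Weyl inequality, with the dependence on the coefficients recorded.

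\begin{lemma}\label{lem:weyl}
Let $\mathbf G=(G_1,\ldots,G_R)$ be integral forms of degree $2\le j\le d$. Suppose that their coefficients are at most $A\ge1$ in size and that their Birch locus has codimension at least $K'$. Let $P$ be a real polynomial with $\deg(P-\bb\cdot\mathbf G)<j$. Let $w$ be smooth, with support and derivatives $O(1)$, and let $1\le Y\le B$. Then either
\[
 \sum_\bx w(\bx/B)e(P(\bx))\ll B^{n+\ve}Y^{-K'/2^{j-1}},
\]
or there is an integer $1\le q\ll(AY^{j-1})^R$ with $\|q\bb\|\ll(AY^{j-1})^RB^{-j}$.
\end{lemma}

\begin{proof}
Fourier inversion removes $w$ and changes only the linear terms of $P$. For $\mathbf h=(\mathbf h_1,\ldots,\mathbf h_{j-1})$, let $\Gamma(\mathbf h)$ be the $n\times R$ matrix with columns $\nabla\partial_{\mathbf h_1}\cdots\partial_{\mathbf h_{j-1}}G_\nu$. We use Weyl differencing and Davenport's shrinking lemma \cite[Lemmas~2.1--2.4]{Bir62}, neither of which depends on the size of the coefficients. They bound the $2^{j-1}$-th power of the sum, normalized by $B^n$, by a constant times
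\[
 B^\ve Y^{-(j-1)n}\,\#\{\mathbf h\in\ZZ^{(j-1)n}:|\mathbf h|\le Y,\ \|\Gamma(\mathbf h)\bb\|\ll Y^{j-1}B^{-j}\}.
\]

If $\Gamma(\mathbf h)$ has rank $R$ for some counted $\mathbf h$, let $q$ be the absolute value of a nonzero maximal minor. Cramer's rule then gives the second alternative. Otherwise all counted $\mathbf h$ lie on the cone where the rank drops. This cone meets the diagonal in the Birch locus, so has codimension at least $K'$. It has bounded degree, so the count is $O(Y^{(j-1)n-K'})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vino}]
Let $f(\bx)$ be the summand and put $\Sigma=B^{-n}\sum f(\bx)$. Let $V$ be the matrix whose columns are the vectors of Lemma~\ref{lem:directions}, and let $T=\lfloor B^{1/(5R)}\rfloor$. Averaging over shifts and applying H\"older's inequality gives
\[
 |\Sigma|^{2s}\ll T^{-2rs}B^{-n}\sum_\bx
 \Big|\sum_{\by_1,\ldots,\by_s\in[1,T]^r}\prod_{i=1}^sf(\bx+V\by_i)\Big|^2.
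\]
Sort the tuples by their moments $\sum_i\by_i^\kappa$ of order at most $4r$. The number of classes is $O(T^{4r\binom{5r}r})=O(T^{rs/10})$. Cauchy--Schwarz over the classes yields
\begin{equation}\label{eq:holder}
 |\Sigma|^{2s}\ll T^{rs/10-2rs}\sum_{\by_i,\by_i'}
 \Big|B^{-n}\sum_\bx\prod_{i=1}^sf(\bx+V\by_i)\overline{f(\bx+V\by_i')}\Big|,
\end{equation}
where the outer sum is restricted by $\mu_\kappa=0$ for $|\kappa|_1\le4r$. By Lemma~\ref{lem:moments}, the tuples with $\mu_\kappa=0$ for all $|\kappa|_1\le\ell$ contribute $O(T^{-2rs/5})$.

For any other tuple, let $i_0\in(4r,\ell]$ be the least order of a nonzero $\mu_\kappa$. By Taylor's formula, the phase of the inner sum is $\bb\cdot\mathbf G$ plus terms of lower degree, where
\[
 \mathbf G=\sum_{|\kappa|_1=i_0}\mu_\kappa\,\partial^\kappa\bF/\kappa!.
\]
These are integral forms of degree $j=d-i_0\in[d/2,d-4r)$, with coefficients $O(T^\ell)$. A relation among their gradients is a nontrivial relation among those of the $\partial^\kappa F_\nu$. Hence their Birch locus has codimension at least $K/2$.

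Apply Lemma~\ref{lem:weyl} with $Y=B^{1/(100R)}$. We have $(AY^{j-1})^R\ll B^{11d/100}$ and $j\ge d/2$, so the hypothesis on $\bb$ excludes the second alternative. Moreover,
\[
 K\ge2^{d-r/4}\ge40rs\,2^{d-4r}
\]
for large $d$. The normalized inner sum in \eqref{eq:holder} is therefore
\[
 \ll B^\ve Y^{-20rs}\ll T^{-rs/2}.
\]
There are at most $T^{2rs}$ tuples, so these too contribute $O(T^{-2rs/5})$. Thus $\Sigma\ll T^{-r/5}$, as required.
\end{proof}

\section{The circle method}\label{sec:circle}

There is a single major arc $\mathfrak M=[-B^{1/2-d},B^{1/2-d}]$. For $U\ge1$, the minor arcs are $\mathfrak m(U)=[-U,U]\setminus\mathfrak M$.

\subsection{The minor arcs}
Take $g=\lceil2\delta d\rceil$ and $k=d-g$ in \eqref{eq:parameters}.

\begin{proposition}\label{prop:minor}
Under the hypotheses of Theorem~\ref{thm:count},
\[
 \int_{\mathfrak m(\Delta)}|S(\alpha)|\,\mathrm d\alpha\ll B^{n-d-1}.
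\]
\end{proposition}

\begin{proof}
For large $d$, \eqref{eq:hyp} gives
\[
 \frac K{12d^22^k}\ge\frac{2^{\delta d}}{12d^2}\ge3d.
\]
By Proposition~\ref{prop:pointwise} and Lemma~\ref{lem:small}, we have $S(\alpha)\ll B^{n-3d}$ on $\mathfrak m(\Delta)\setminus E$. This suffices there, since $\Delta\le B^{d/100}$.

Now let $\alpha\in E$. We claim that $\bb=\alpha\bt$ satisfies the hypothesis of Proposition~\ref{prop:vino}. Suppose instead that $\|q\alpha\bt\|\le B^{-3d/8}$ with $1\le q\le B^{d/8}$. Let $t$ be the integer nearest to $q\alpha\theta_1$. Since $\Delta^{-1}\le|\alpha|\le\Delta$, we have $t\ne0$ and $|t|\le B^{d/4}$. But
\[
 t\vartheta=q\alpha\theta_2+O(B^{-3d/8}),
\]
so $\|t\vartheta\|\ll B^{-3d/8}$. This contradicts \eqref{eq:good} at the scale $B^{d/4}$, and the claim follows.

Since \eqref{eq:hyp} also gives $K\ge2^{d-r/4}$, we obtain $S(\alpha)\ll B^{n-d/(13000R)}$ on $E$. For large $d$ we have $15R^2(g+1)\le d/(30000R)$. Proposition~\ref{prop:metric} therefore gives
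\[
 \int_E|S(\alpha)|\,\mathrm d\alpha\ll B^{n-d+d/(30000R)-d/(13000R)}\le B^{n-d-1}.\qedhere
\]
\end{proof}

\subsection{The major arc}

\begin{lemma}\label{lem:major}
Let $U\ge B$, and suppose that $\int_{\mathfrak m(U)}|S(\alpha)|\,\mathrm d\alpha\ll B^{n-d-1}$. Then \eqref{eq:asymptotic} holds uniformly for $\tau\in\RR$ and $B/U\le\eta\le1$.
\end{lemma}

\begin{proof}
Selberg's construction \cite{Vaa85} provides continuous functions $h_-\le\mathbf1_{(-\eta,\eta)}\le h_+$ within $1/U$ of the indicator in $L^1$, with Fourier transforms supported in $[-U,U]$. So $N_\omega(B;\tau,\eta)$ lies between the two integrals
\[
 \int_{-U}^US(\alpha)\widehat h_\pm(\alpha)e(-\alpha\tau)\,\mathrm d\alpha.
\]
We have $\widehat h_\pm\ll\eta$ everywhere, so the minor arcs contribute $O(\eta B^{n-d-1})$. On $\mathfrak M$ we have $\widehat h_\pm=2\eta+O(\eta/B)$.

Put $I(\gamma)=\int\omega(\by)e(\gamma F(\by))\,\mathrm d\by$. For $\alpha\in\mathfrak M$ and $|\bx|\le B$, the gradient of $\alpha F$ is $O(B^{-1/2})$. Poisson summation and integration by parts give $S(\alpha)=B^nI(B^d\alpha)+O(1)$. Since $\nabla F\ne\mathbf0$ on the support of $\omega$, the function $I$ decays rapidly, and $\mathfrak J_\omega(t)=\int I(\gamma)e(-t\gamma)\,\mathrm d\gamma$. Hence $\mathfrak M$ contributes the right hand side of \eqref{eq:asymptotic} to both integrals.
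\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:count} and Corollary~\ref{cor:gaps}]
We have $B/\Delta=B^{-g}\le B^{-\delta d}$. Theorem~\ref{thm:count} thus follows from Proposition~\ref{prop:minor} and Lemma~\ref{lem:major}.

Suppose that $F$ is indefinite. The set $\{\nabla F\ne\mathbf0\}\subseteq\RR^n$ is dense and connected, because its complement is algebraic of codimension at least $2$. It therefore contains a zero of $F$. Choose $\omega$ positive there, so that $\mathfrak J_\omega(0)>0$. Fix $\tau$ and $0<\eta\le1$, and let $B^{d/4}\to\infty$ through good scales. Then \eqref{eq:asymptotic} is eventually positive, which proves Theorem~\ref{thm:main}.

For the corollary, choose $\omega$ positive at a point where $F=1$. Such a point is nonsingular by Euler's identity. All large scales are good, so we may take $B=\tau^{1/d}$ and $\eta=\tau^{-\delta}$.
\end{proof}

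\section{Separated variables}\label{sec:split}

Here Section~\ref{sec:vino} is not needed, because $\alpha$ and $\vartheta\alpha$ cannot both be exceptional.

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Take $g=\lfloor(d-17)/8\rfloor\ge1$, so that $k=d-g\le7d/8+3$. By Lemma~\ref{lem:major} with $U=B^2$, it is enough to prove that
\begin{equation}\label{eq:goal}
 S(\alpha)\ll B^{n-d-3}\qquad(\alpha\in\mathfrak m(B^2)).
\end{equation}

We fix the variables of one form and apply Section~\ref{sec:diff} to the other, with $R=1$ and $\bt=1$. The exponent saved in \eqref{eq:pointwise} is at least $200d/96\ge d+3$. Lemma~\ref{lem:small} for $G_1$ therefore gives \eqref{eq:goal} when $|\alpha|\le\Delta^{-1}$. For larger $\alpha$, let $Z$ be as in \eqref{eq:Z} with $R=1$, $\bt=1$ and $M=B^{k-1}$. It suffices to show that $Z(\alpha)$ and $Z(\vartheta\alpha)$ do not both vanish.

Put $Q=\Delta^2B=B^{2g+3}$ and $X=\Delta B^{1/10}$. Our choice of $g$ ensures that $M^{1/3}\ge Q$. Given $\phi\in\RR$, choose coprime $a,q$ with
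\[
 1\le q\le B^d/Q=M/(\Delta B),\qquad|q\phi-a|\le QB^{-d}.
\]
The terms of \eqref{eq:Z} with $|\xi|>X$ contribute $o(1)$. If $q>Q$, then Lemma~\ref{lem:bilinear} bounds the sum over $1\le|\xi|\le X$ by $O(B^\ve XQ^{-1/2})=o(1)$. Thus $Z(\phi)=0$ forces $q\le Q$.

Suppose that $Z(\alpha)=Z(\vartheta\alpha)=0$. Then there are $1\le q,q'\le Q$ and integers $a,a'$ with
\[
 |q\alpha-a|\le QB^{-d},\qquad|q'\vartheta\alpha-a'|\le QB^{-d}.
\]
Here $a\ne0$, since $|\alpha|>\Delta^{-1}>QB^{-d}$. The positive integer $t=|a|q'$ satisfies
\[
 t\ll Q^2B^2\le B^{(d-1)/2},\qquad
 \|t\vartheta\|\ll Q^2B^{-d}\le B^{-(d+5)/2}.
\]
This contradicts \eqref{eq:good} at the scale $B^{d/2}$, and \eqref{eq:goal} follows.
\end{proof}

\end{document}
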